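\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,array}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\bw}{\mathbf w}
\newcommand{\bd}{\mathbf d}
\newcommand{\br}{\mathbf r}
\newcommand{\bm}{\mathbf m}
\newcommand{\bq}{\mathbf q}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\proofstep}[2]{\par\medskip\noindent\textbf{Step #1. #2.}\par\nobreak\smallskip\noindent\ignorespaces}

\title[Asymptotic stability for the planar cubic--quintic NLS]{Radial asymptotic stability of ground states for the planar cubic--quintic NLS}
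\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the equation
\[
 i\partial_tu+\Delta u=-|u|^2u+|u|^4u,\qquad (t,x)\in\R\times\R^2,
\]
above its scattering threshold. Its ground states $\varphi_\omega$, $0<\omega<3/16$, take every mass larger than that of the cubic ground state. We prove that, for all but countably many $\omega$ in this whole interval, every radial $H^1$ solution starting near $\varphi_\omega$ converges in $H^1$ to the sum of a standing wave and a free wave. No spectral condition or Fermi golden rule is assumed, and no numerical computation is used. The golden rule is established for every internal mode, at whatever order it occurs, by analytic continuation in $\omega$. The continuation exploits the logarithmic singularity of the planar resolvent at the edge of the continuous spectrum.
\end{abstract}
\maketitle

\section{Introduction}
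This paper concerns the long-time behavior of solutions to the cubic--quintic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{eq:cq}
 i\partial_tu+\Delta u=-|u|^2u+|u|^4u,\qquad (t,x)\in\R\times\R^2.
\end{equation}
Every $u_0\in H^1(\R^2)$ generates a global solution \cite{CS}, along which the mass and the energy
\[
 M(u):=\int|u|^2\,dx,\qquad
 E(u):=\int\Bigl(\frac12|\nabla u|^2-\frac14|u|^4+\frac16|u|^6\Bigr)dx
\]
are constant. Let $Q$ be the positive radial solution of $-\Delta Q+Q-Q^3=0$, and put $m_Q:=M(Q)$. All solutions with $M(u)\leq m_Q$ scatter. Below $m_Q$ this is a theorem of Cheng \cite{Cheng}. At $m_Q$ it was proved by Murphy \cite{Murphy} for radial data and by Yang, Zhang, and Liu \cite{YZL} for general data.

Above $m_Q$ there are standing waves $e^{i\omega t}\varphi_\omega$, where the \emph{ground state} $\varphi_\omega$ is the positive radial solution of
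\begin{equation}\label{eq:gs}
 -\Delta\varphi+\omega\varphi-\varphi^3+\varphi^5=0,\qquad 0<\omega<\tfrac3{16}.
\end{equation}
They are the reason why the threshold in \cite{YZL} is sharp. This raises the next question:
\emph{Does a solution that starts near a ground state shed its excess mass and energy as radiation and settle down to a ground state?}

\subsection{Related work}
\noindent\textit{Conditional asymptotic stability.}
The linearization at a ground state may have nonzero eigenvalues, called internal modes. They oscillate forever in the linear flow. In the nonlinear flow they lose energy if a suitable harmonic couples to the continuous spectrum. This nonvanishing condition is the Fermi golden rule of Sigal \cite{Sigal}, Buslaev and Perelman \cite{BP}, and Soffer and Weinstein \cite{SW}. Harmonics of arbitrary order were treated in \cite{GS,CMiz}, and several modes in \cite{Cuccagna,CM}.

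The result closest to ours is that of Cuccagna and Tarulli \cite{CT}, which builds on \cite{Miz}. They prove asymptotic stability in $H^1(\R^2)$ for even data. They assume that there is one internal mode, that there are no embedded eigenvalues or threshold resonances, and that the golden rule holds. In the works just cited on translation-invariant NLS, the golden rule is a hypothesis.

\medskip\noindent\textit{Verification of the hypotheses.}
On the line, Martel \cite{Martel1,Martel2} proved asymptotic stability of small cubic--quintic solitons, and Rialland \cite{Rialland} treated other perturbations of the cubic equation. There the solitons are explicit or nearly so, and the internal mode, if present, radiates through its second harmonic. In the plane, the golden rule for the vortex of the abelian Yang--Mills--Higgs model was verified with computer assistance \cite{LPPSS}. Embedded eigenvalues were excluded by Li and Yang \cite{LiYang} for the three-dimensional cubic NLS, and by Kim \cite{Kim} for pure powers, including the planar cubic case. A related coercivity property of $Q$ was checked numerically in \cite{FMR}.

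\medskip\noindent\textit{The ground states of \eqref{eq:cq}.}
Uniqueness and nondegeneracy of $\varphi_\omega$ are known \cite{CS,LRN}. Carles and Sparber \cite{CS} proved orbital stability of the set of energy minimizers of each mass $m>m_Q$. Monotonicity of $\omega\mapsto M(\varphi_\omega)$ was conjectured in \cite{CS,LRN}. It is closely tied to the uniqueness of minimizers, which is treated in \cite{Jiang}. We need positivity of the derivative and give a direct proof of it.

\begin{table}[!htbp]
\caption{Long-time behavior for \eqref{eq:cq}}
\centering\footnotesize
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{.46\textwidth}>{\raggedright\arraybackslash}p{.28\textwidth}>{\raggedright\arraybackslash}p{.18\textwidth}@{}}
\hline
Data & Behavior & Reference\\
\hline
$M(u_0)\leq m_Q$ & Scattering & \cite{Cheng,Murphy,YZL}\\
Near a minimizer of mass $m>m_Q$ & Orbital stability & \cite{CS}\\
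Even, near $\varphi_\omega$, under spectral and golden rule hypotheses & Ground state plus radiation & \cite{CT}\\
\hline
Radial, near $\varphi_\omega$, for all but countably many $\omega\in(0,3/16)$ & Ground state plus radiation & Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\end{table}

\subsection{The main result}
\begin{theorem}[Asymptotic stability]\label{thm:main}
There is a countable set $\mathcal E\subset(0,3/16)$ with the following property. For each $\omega_0\in(0,3/16)\setminus\mathcal E$ there exist $\delta_0,C>0$ such that, if $u_0\in H^1(\R^2)$ is radial and
\[
 \delta:=\|u_0-\varphi_{\omega_0}\|_{H^1}<\delta_0,
\]
then the solution of \eqref{eq:cq} with $u(0)=u_0$ satisfies
\[
 \bigl\|u(t)-e^{i\theta(t)}\varphi_{\omega_\pm}-e^{it\Delta}u_\pm\bigr\|_{H^1}\longrightarrow0,
 \qquad \dot\theta(t)\longrightarrow\omega_\pm\qquad(t\to\pm\infty)
\]
for some $\theta\in C^1(\R)$, $\omega_\pm\in(0,3/16)$, and $u_\pm\in H^1(\R^2)$ with
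$|\omega_\pm-\omega_0|+\|u_\pm\|_{H^1}\leq C\delta$.
\end{theorem}

In terms of the conserved quantities, the theorem describes the lowest energy levels at almost every mass above the threshold. Put $e(m):=\inf\{E(v):v\in H^1,\ M(v)=m\}$.

\begin{corollary}\label{cor:mass}
For all but countably many $m>m_Q$ there exists $\varepsilon>0$ such that every radial $H^1$ solution with $M(u)=m$ and $E(u)<e(m)+\varepsilon$ decomposes, in both time directions, into a ground state standing wave and a free wave as in Theorem~\ref{thm:main}.
\end{corollary}

Theorem~\ref{thm:main} is not restricted to small or large ground states, and it allows any number of internal modes. We do not know whether the conclusion holds for $\omega_0\in\mathcal E$, and we do not treat nonradial perturbations.

\subsection{Difficulties and strategy of the proof}
Rescale the frequency to $1$. An internal mode of frequency $\Omega\in(0,1)$ first meets the continuous spectrum through its $N$th harmonic, where $(N-1)\Omega<1<N\Omega$. Its golden rule coefficient $\Gamma_N$ is an oscillatory integral built from $N-1$ successive solutions of linear equations. Neither the ground state nor the modes are explicit, and $N$ is unbounded: near the threshold mass there is a mode with $\Omega\sim\sqrt\omega$. We therefore make no attempt to evaluate $\Gamma_N$ at the given $\omega$. We show instead that it cannot vanish on an interval.

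\medskip\noindent\textit{Factorization.}
We factor the linearized operator using the phase and scaling directions. This is a radial planar version of the conjugations used on the line in \cite{CGNT,Martel1}. Together with a Pohozaev function of the type used in \cite{ShW}, it gives orbital stability for every $\omega$. It also shows that the radial linearization at $Q$ has no nonzero real eigenvalue and no threshold resonance.

\medskip\noindent\textit{Eigenvalue branches.}
As $\omega$ decreases, each internal mode follows an analytic branch. One branch reaches $\omega=0$ and bifurcates from the generalized kernel at $Q$, as in \cite{CP}. Every other branch ends at the edge of the continuous spectrum. In the plane such a branch is not analytic at its endpoint, a phenomenon known for Schr\"odinger operators \cite{KS}. We turn this to our advantage: no nonzero analytic function of $(\omega,\Omega)$ can vanish along the branch.

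\medskip\noindent\textit{The golden rule.}
Suppose that $\Gamma_N$ vanishes on an interval, and continue this identity toward the left end of the branch. A lower harmonic may enter the continuous spectrum on the way. At such a point $\Gamma_N$ is a rational function of a logarithm. It then vanishes for every boundary condition imposed on that harmonic at infinity, and the identity continues past the point.

On the branch that reaches $\omega=0$, all harmonics eventually lie in the spectral gap, and an adiabatic expansion shows that $\Gamma_N\neq0$. On any other branch, the identity extends from the curve to all frequencies. At high frequency it says that an integral of three Bessel functions vanishes, and this integral is positive.

\medskip\noindent\textit{Radiation.}
We expand the solution in the mode amplitudes, following the refined profiles of Cuccagna and Maeda \cite{CM}. We keep only the radiating part of each resonant term as a source. For this reason the golden rule is needed only for pure powers of each mode. The mass carried away by each source is computed from the outgoing resolvent, and orbital stability bounds the total.

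\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains the factorization and orbital stability. Section~\ref{sec:limit} treats the limit $\omega\to0$, and Section~\ref{sec:branches} the eigenvalue branches. The golden rule is proved in Section~\ref{sec:fgr} and the spacetime bounds in Section~\ref{sec:rad}. Theorem~\ref{thm:main} and Corollary~\ref{cor:mass} follow in Section~\ref{sec:proof}. The two appendices contain the linear estimates and the proofs of two technical lemmas.

\section{Preliminaries and orbital stability}\label{sec:prelim}

\subsection{Notation}
All functions of $x$ are radial, $r=|x|$, and a prime on such a function denotes $\partial_r$. For $\gamma\in\R$ put $L^2_\gamma:=e^{-\gamma\langle x\rangle}L^2$ and $H^2_\gamma:=e^{-\gamma\langle x\rangle}H^2$, so that $H^2_\gamma\cdot H^2_{\gamma'}\subset H^2_{\gamma+\gamma'}$. We use the same symbols for spaces of pairs. The dot product on $\mathbb C^2$ is bilinear, $\sigma_1$ exchanges the two components, and $\sigma_3:=\operatorname{diag}(1,-1)$. The Fourier transform is unitary, $J_0,Y_0,I_0,K_0$ are the Bessel functions, and $\Lambda:=1+x\cdot\nabla$.

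\subsection{Ground states and the linearized operator}
The substitution $u(t,x)\mapsto\mu^{1/2}u(\mu t,\mu^{1/2}x)$ relates solutions of \eqref{eq:cq} to those of
\begin{equation}\label{eq:nls}
 i\partial_tu+\Delta u=F(u),\qquad F(u):=f(|u|^2)u,\qquad f(\rho):=-\rho+\mu\rho^2.
\end{equation}
The ground state $\varphi_\mu$ corresponds to the positive solution $\phi=\phi^\mu$ of $-\Delta\phi+\phi+F(\phi)=0$, and $\phi^0=Q$. From now on the parameter is $\mu\in[0,3/16)$. Set
\begin{gather*}
 B:=\phi^2f'(\phi^2),\qquad A:=f(\phi^2)+B,\qquad L_\pm:=-\Delta+1+A\pm B,\\
 \cL(\tau):=\begin{pmatrix}-\Delta+1+A+\tau&B\\B&-\Delta+1+A-\tau\end{pmatrix},
 \qquad \cH:=\sigma_3\cL(0).
\end{gather*}
The linearized equation is $i\partial_t(\eta,\bar\eta)=\cH(\eta,\bar\eta)$, and $\sigma_3\cL(\tau)=\cH+\tau$. The spectrum of $\cH$ is symmetric under $\tau\mapsto-\tau$, and its essential part is $\R\setminus(-1,1)$. With $a=U+V$ and $b=U-V$, the equation $\cL(\tau)(U,V)=0$ reads
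\begin{equation}\label{eq:ab}
 L_+a+\tau b=0,\qquad L_-b+\tau a=0.
\end{equation}

We use the following known facts \cite{CS,LRN,Kwong,W85}. Equation \eqref{eq:gs} has nonzero $H^1$ solutions only for $0<\omega<3/16$. For each $\mu\in[0,3/16)$ the positive radial solution $\phi$ is unique, $\phi'<0$ for $r>0$, and $L_+$ is invertible on radial functions. Moreover $L_-\geq0$, with kernel spanned by $\phi$. At $\mu=0$, the operator $L_+$ has one negative eigenvalue, and the radial generalized kernel of $\cH$ has dimension four.

By the implicit function theorem, $\mu\mapsto\phi^\mu$ is analytic on $[0,3/16)$ with values in $H^2_\gamma$, for every $\gamma<1$. Indeed, the perturbed solution is the bottom eigenfunction of its own $L_-$, hence positive. By continuity, $L_+$ has one negative eigenvalue for every $\mu$. Direct computation gives
\begin{equation}\label{eq:Lambda}
 L_+\Lambda\phi=\vartheta\phi,\qquad \vartheta:=-2+2\mu\phi^4,\qquad L_-(r^2\phi)=-4\Lambda\phi.
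\end{equation}
Put $m(\mu):=M(\phi^\mu)=M(\varphi_\mu)$. The ground state of \eqref{eq:nls} with frequency $\omega$ is
\[
 \phi_\omega(x):=\omega^{1/2}\phi^{\mu\omega}(\omega^{1/2}x),
\]
and its mass is $m(\mu\omega)$. Differentiating the equation in $\omega$ and in $\mu$, and using \eqref{eq:Lambda}, we find
\begin{equation}\label{eq:mass}
 \mu\,\frac{dm}{d\mu}=-2\langle L_+^{-1}\phi,\phi\rangle,\qquad
 \frac{dm}{d\mu}(0)=\langle\Lambda Q,Q^5\rangle=\frac23\|Q\|_6^6.
\end{equation}

\subsection{Factorization and coercivity}
Let $k:=-r\phi'/\phi$. It satisfies
\begin{equation}\label{eq:riccati}
 rk'=k^2-r^2\bigl(1+f(\phi^2)\bigr).
\end{equation}
Define $T_1:=\partial_r+k/r$ and $T_2:=\partial_r+(k-1)/r$, with formal adjoints taken in $L^2(r\,dr)$, and
\[
 M_+:=L_++\frac{4-4k+6rk'}{r^2},\qquad M_-:=L_-+\frac{4-4k+2rk'}{r^2}.
\]

\begin{lemma}\label{lem:factor}
As differential operators on $(0,\infty)$,
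\[
 L_-=T_1^*T_1,\qquad T_2T_2^*=M_-,\qquad
 T_1L_+T_1^*=T_2^*M_+T_2-\frac{4\mu(\phi^4)'}{r}.
\]
\end{lemma}
\begin{proof}
The first two identities follow from \eqref{eq:riccati}. For the third, take a real $\chi\in C_c^\infty(0,\infty)$ and put $\xi:=r\phi\chi$ and $\psi:=T_2\xi=r\phi\chi'$. Then $-T_1^*\xi=2\chi\Lambda\phi+\psi$ and $\Lambda\phi=(1-k)\phi$. In the next display all integrals are with respect to $r\,dr$. By \eqref{eq:Lambda}, the identity $2r\phi\Lambda\phi=(r^2\phi^2)'$, and integration by parts,
\begin{align*}
 \langle L_+(2\chi\Lambda\phi),2\chi\Lambda\phi\rangle
 &=\int\frac{4(1-k)^2}{r^2}\psi^2-4\int\vartheta\phi\chi\psi-\int\frac{2\vartheta'}r\xi^2,\\
 2\langle L_+(2\chi\Lambda\phi),\psi\rangle
 &=4\int\vartheta\phi\chi\psi-4\int\bigl(\Lambda\phi\,\Delta\chi+2(\Lambda\phi)'\chi'\bigr)\psi\\
 &=4\int\vartheta\phi\chi\psi+\int\frac{6rk'+4k(1-k)}{r^2}\psi^2.
\end{align*}
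Adding $\langle L_+\psi,\psi\rangle$ shows that the two sides of the third identity have the same quadratic form.
\end{proof}

We also use the function
\[
 \iota:=2k^2-2k+1-r^2\bigl(2-\phi^2+\tfrac23\mu\phi^4\bigr).
\]
By \eqref{eq:riccati},
\begin{equation}\label{eq:iota}
 \Bigl(\frac{\phi^2\iota}r\Bigr)'=-\frac{\phi^2}{r^2}-\phi^4\bigl(1-\tfrac43\mu\phi^2\bigr),\qquad
 2rk'=\iota+2k-1+r^2\phi^2\bigl(1-\tfrac43\mu\phi^2\bigr).
\end{equation}
Since $\phi$ decreases, integration from infinity gives $\iota>0$ wherever $\mu\phi^2\leq3/4$.

\begin{proposition}\label{prop:coercive}
Let $0<\mu<3/16$. Then $\langle L_+a,a\rangle>0$ for every nonzero radial $a\in H^1$ orthogonal to $\phi$, and $dm/d\mu>0$.
\end{proposition}
\begin{proof}
We claim that $rk'>k-\frac12$ for all $r>0$. Where $\mu\phi^2\leq3/4$, this follows from \eqref{eq:iota}. The set where $\mu\phi^2\geq1/2$, if nonempty, is an interval starting at $0$, and on it $q:=-1-f(\phi^2)$ is nondecreasing. The function $h:=k/r$ satisfies
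\[
 h''=(2h-r^{-1})h'+r^{-2}h+q',\qquad h'(0)=q(0)/2>0.
\]
At a first zero of $h'$ in this interval we would have $h''>0$, which is impossible. Hence $rk'=k+r^2h'>k$ there, and the claim follows.

The claim gives $M_+\geq L_++r^{-2}$. The last operator is nonnegative on $C_c^\infty(0,\infty)$ because it annihilates the positive function $-\phi'$. Lemma~\ref{lem:factor} therefore yields
\begin{equation}\label{eq:lower}
 \langle L_+a,a\rangle\geq4\mu\int\frac{|(\phi^4)'|}r|\xi|^2\,dx,\qquad
 \xi(r):=\frac1{r\phi(r)}\int_r^\infty\phi a\,s\,ds,
\end{equation}
for $a=T_1^*\xi\in C_c^\infty(0,\infty)$ orthogonal to $\phi$. Such functions are dense in $H^1\cap\phi^\perp$, since a point has zero capacity in the plane. By Fatou's lemma, \eqref{eq:lower} holds on that whole space. This proves the first assertion.

If $dm/d\mu=0$, then \eqref{eq:mass} shows that $a=L_+^{-1}\phi$ is orthogonal to $\phi$ and $\langle L_+a,a\rangle=0$, a contradiction. Thus $dm/d\mu$ keeps the sign it has at $0$.
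\end{proof}

We record two consequences for $0<\mu<3/16$. First, the criterion of \cite{W86,GSS} gives orbital stability: if $u(0)$ is radial and $\delta=\|u(0)-\phi\|_{H^1}$ is small, then
\begin{equation}\label{eq:orbital}
 \sup_{t\in\R}\inf_{\theta\in\R}\|u(t)-e^{i\theta}\phi\|_{H^1}\lesssim\delta.
\end{equation}
Second, the eigenvalue $0$ of $\cH$ has algebraic multiplicity two \cite{W85}. If $\cL(\tau)(U,V)=0$ with $\tau\neq0$ and $0\neq(U,V)\in L^2$, then $a\perp\phi$ by \eqref{eq:ab}, so
\begin{equation}\label{eq:krein}
 \tau\bigl(\|V\|_2^2-\|U\|_2^2\bigr)=\tfrac12\langle L_+a,a\rangle+\tfrac12\langle L_-b,b\rangle>0.
\end{equation}
Hence all nonzero eigenvalues are real and semisimple.

\subsection{Solutions of the radial system}
For $\tau>0$ put $\kappa:=\sqrt{1-\tau}$ and
\[
 j_\tau:=I_0(\kappa r),\qquad y_\tau:=K_0(\kappa r)+I_0(\kappa r)\log\kappa.
\]
These solutions of $(-\Delta+1-\tau)V=0$ on $(0,\infty)$ are entire in $\tau$ and real for real $\tau$. They satisfy $r(j_\tau y_\tau'-j_\tau'y_\tau)=-1$.

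We call $\bw=(U,V)$ \emph{tame} if $\bw\in H^2\times H^2_{-\gamma}$ for some $\gamma<1$. Suppose that $\bw$ is tame and $\cL(\tau)\bw\in L^2_\gamma$ for some $\gamma>\re\kappa$. Variation of constants gives
\begin{equation}\label{eq:tail}
 V=\alpha(\bw)j_\tau+\beta(\bw)y_\tau+\widetilde V,\qquad
 \beta(\bw)=\frac1{2\pi}\int j_\tau\,(-\Delta+1-\tau)V\,dx,
\end{equation}
where $\widetilde V$ decays at an exponential rate larger than $\re\kappa$. For $\tau<1$, the function $V$ decays exactly when $\alpha(\bw)+\beta(\bw)\log\kappa=0$.

\begin{lemma}\label{lem:ode}
Let $0\leq\mu<3/16$ and $\tau>0$.
\begin{enumerate}
\item[(i)] The system $\cL(\tau)\bw=0$ on $(0,\infty)$ has a unique solution
\[
 \br=K_0(\sqrt{1+\tau}\,r)\bigl((1,0)+O(e^{-r})\bigr)\qquad(r\to\infty).
\]
Near $0$ we have $\br=\bd\log r+O(1)$, where $\bd=(d_1,d_2)\in\R^2$ is analytic in $(\mu,\tau)$. The solution $\br$ is regular at $0$ if and only if $(\mu,\tau)$ lies in
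\[
 \cZ:=\{(\mu,\tau):\bd(\mu,\tau)=0\}.
\]
\item[(ii)] The regular solution $\Psi=\Psi(\mu,\tau)$ with $\Psi|_{r=0}=(-d_2,d_1)$ is real and tame. It is analytic in $(\mu,\tau)$ with values in $H^2_{\gamma_1}\times H^2_{-\gamma_2}$ whenever $\gamma_1<1$ and $\gamma_2>\re\kappa$. The coefficients $\alpha:=\alpha(\Psi)$ and $\beta:=\beta(\Psi)$ are analytic in $(\mu,\tau)$, and they vanish simultaneously exactly on $\cZ$. Off $\cZ$, every tame solution of $\cL(\tau)\bw=0$ is a multiple of $\Psi$. For $\bw$ as in \eqref{eq:tail},
\begin{equation}\label{eq:green}
 \int\cL(\tau)\bw\cdot\Psi\,dx=2\pi\bigl(\alpha\,\beta(\bw)-\beta\,\alpha(\bw)\bigr).
\end{equation}
\item[(iii)] Let $0\leq\gamma_1<1$ and $|\gamma_2|<1$. The operator
$\cL(\tau):H^2_{\gamma_1}\times H^2_{\gamma_2}\to L^2_{\gamma_1}\times L^2_{\gamma_2}$
is Fredholm of index $-1$, $0$, or $1$ according as $\gamma_2>\re\kappa$, $|\gamma_2|<\re\kappa$, or $\gamma_2<-\re\kappa$.
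\item[(iv)] Let $\mu$ range over a compact subset of $[0,3/16)$, let $\tau$ be large, and put $\ell:=\sqrt{\tau-1}$. Then $(\mu,\tau)\notin\cZ$, and a multiple $(U,V)$ of $\Psi$ satisfies
\[
 \ell\,|V-J_0(\ell r)|+\ell^2|U|\lesssim(\ell r)^{-1/2}.
\]
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:proofs}. It follows from the lemma that $\tau\geq1$ is an eigenvalue if and only if $(\mu,\tau)\in\cZ$. A number $\tau\in(0,1)$ is an eigenvalue if and only if
\begin{equation}\label{eq:D}
 D(\mu,\tau):=\alpha(\mu,\tau)+\beta(\mu,\tau)\log\sqrt{1-\tau}=0.
\end{equation}
If $\beta(\mu,1)\neq0$, there is no nonzero bounded solution at $\tau=1$.

\section{The cubic limit and the slow mode}\label{sec:limit}

\subsection{The spectrum at the cubic ground state}
The absence of embedded eigenvalues at $Q$ is contained in \cite{Kim}. We need a statement that also covers the gap and its edge. The positivity argument in Step~2 below is in the spirit of \cite{LiYang}.

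\begin{proposition}\label{prop:cubic}
Let $\mu=0$. Then $\bd(0,\tau)\neq0$ for all $\tau>0$, there is no eigenvalue in $(0,1)$, and $\beta(0,1)\neq0$.
\end{proposition}
\begin{proof}
\proofstep{1}{The transformed system}
Write $M_\pm=-\Delta+m_\pm$ and $p:=r^2Q^2$. By \eqref{eq:iota}, we have $\iota>0$ and
\[
 r^2m_+=r^2+1+2k+3\iota,\qquad r^2m_-=r^2+3-2k+\iota.
\]
Substituting $2r^2=2k^2-2k+1+p-\iota$ gives
\[
 r^4(m_+m_--1)=5+2p+6\iota+\iota^2+\iota\bigl(4(k-1)^2+2p\bigr)>0.
\]
Since $m_+>0$, we conclude that
\begin{equation}\label{eq:mpm}
 m_\pm>0,\qquad m_+m_->1.
\end{equation}

Let $(a,b)$ be a real regular solution of \eqref{eq:ab} with $\tau>0$. Put $\psi_+:=T_2T_1b$ and $\psi_-:=-\tau^{-1}M_+\psi_+$. From $L_+L_-b=\tau^2b$ and Lemma~\ref{lem:factor} we obtain
\begin{equation}\label{eq:psi}
 M_+\psi_++\tau\psi_-=0,\qquad M_-\psi_-+\tau\psi_+=0.
\end{equation}
Near $0$, the functions $\psi_\pm$ are $r^2$ times smooth even functions, and $m_\pm=4r^{-2}+O(1)$. At infinity, $Q=cK_0(r)(1+O(e^{-r}))$, and this relation can be differentiated. Hence $k/r$ and $m_\pm$ tend to $1$, and their derivatives of order $n\geq1$ are $O(r^{-1-n})$.

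\proofstep{2}{The solution $\br$ is singular}
Suppose that $\br$ is regular at $0$, and apply Step~1 to it. As $r\to\infty$,
\[
 \psi_\pm=\bigl((\sqrt{1+\tau}-1)^2+o(1)\bigr)K_0(\sqrt{1+\tau}\,r)>0.
\]
Let $e_\pm\sim r^2$ be the regular solutions of $M_\pm e_\pm=0$. They are positive by \eqref{eq:mpm} and grow like $e^{(1+o(1))r}$. By \eqref{eq:psi},
\[
 re_\pm^2\Bigl(\frac{\psi_\pm}{e_\pm}\Bigr)'=-\tau\int_r^\infty e_\pm\psi_\mp\,s\,ds.
\]
If both $\psi_\pm$ are positive on $(r_0,\infty)$, then both ratios $\psi_\pm/e_\pm$ decrease there. Thus $\psi_\pm>0$ on all of $(0,\infty)$. As $r\to0$, the left side tends to zero and the right side to a negative number. This is a contradiction.

\proofstep{3}{The gap and its edge}
Let $0<\tau\leq1$, and suppose that $(a,b)$ is a real eigenfunction or, for $\tau=1$, a real bounded solution. Then $a$ and $b$ equal constants up to errors that decay exponentially with their derivatives. Hence $\psi_\pm=O(1)$ and $\psi_\pm'=O(r^{-2})$. Multiplying \eqref{eq:psi} by $\psi_\pm$ and integrating gives
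\[
 \int_0^\infty\bigl(\psi_+'^2+\psi_-'^2+m_+\psi_+^2+m_-\psi_-^2+2\tau\psi_+\psi_-\bigr)r\,dr=0.
\]
By \eqref{eq:mpm}, $\psi_+=0$. Therefore $b=(c_0+c_1r^2)Q$. By \eqref{eq:Lambda}, the equation $L_+L_-b=\tau^2b$ becomes $8c_1=\tau^2(c_0+c_1r^2)$. Thus $b=0$ and $a=0$. Since $\Psi\neq0$ by Step~2, this also proves $\beta(0,1)\neq0$.
\end{proof}

\subsection{Harmonics of an internal mode}
Let $\Omega\in(0,1)$ be an eigenvalue. Consider formal power series
\[
 \sU=\phi+\sum_{n\geq1}z^nU_n,\qquad \sV=\phi+\sum_{n\geq1}z^nV_n
\]
satisfying
\begin{equation}\label{eq:series}
 \begin{aligned}
 \bigl(-\Delta+1+f(\sU\sV)+\Omega z\partial_z\bigr)\sU&=0,\\
 \bigl(-\Delta+1+f(\sU\sV)-\Omega z\partial_z\bigr)\sV&=0.
 \end{aligned}
\end{equation}
They represent the pure powers of $z\sim e^{i\Omega t}$ in $e^{-it}u$ and in its conjugate. With $\bw_n:=(U_n,V_n)$, the coefficient of $z^n$ in \eqref{eq:series} is
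\begin{equation}\label{eq:hier}
 \cL(n\Omega)\bw_n=G_n.
\end{equation}
Here $G_1=0$, and $G_n$ is a polynomial in $\phi,\bw_1,\dots,\bw_{n-1}$. Multiplying $\bw_1$ by $c$ corresponds to multiplying each $\bw_n$ by $c^n$.

\begin{lemma}[The slow mode]\label{lem:slow}
For small $\mu>0$, the eigenvalues of $\cH$ in a fixed neighborhood of $0$ are $0$ and $\pm\Omega$, where $\Omega$ is simple and
\[
 \Omega^2=\frac{16\|Q\|_6^6}{3\|xQ\|_2^2}\,\mu+O(\mu^2).
\]
Fix $N\geq1$. If $\mu$ is small enough, depending on $N$, then the $L^2$ solution $\bw_1,\dots,\bw_N$ of \eqref{eq:hier} with $\bw_1\neq0$ satisfies $\beta(\bw_N)\neq0$.
\end{lemma}
\begin{proof}
\proofstep{1}{Removal of the phase}
Let $\sigma=\sum_{n\geq1}\sigma_nz^n$ be a real series and $\Theta:=\Omega^{-1}\sum_{n\geq1}\sigma_nz^n/n$. We look for
\[
 \sU=e^\Theta(a+\Omega b),\qquad \sV=e^{-\Theta}(a-\Omega b),
\]
where $a,b$ are series with $a_0=\phi$ and $b_0=0$. Put $\nu:=\Omega^2$ and $K:=-\Delta+1+\sigma+f(a^2-\nu b^2)$. Then \eqref{eq:series} is the case $\chi=0$ of
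\begin{equation}\label{eq:adiabatic}
 Ka+\nu z\partial_zb=0,\qquad Kb+z\partial_za=\chi\phi,
\end{equation}
where $\chi=\sum_{n\geq1}\chi_nz^n$ is a scalar series.

Regard $\nu$ as an independent small parameter, and require $b_n\perp\phi$. At order $n$ the unknowns $(a_n,b_n,\chi_n)$ enter \eqref{eq:adiabatic} through
\[
 (L_+a_n+n\nu b_n,\ L_-b_n+na_n-\chi_n\phi).
\]
This map is invertible at $\mu=\nu=0$, from $H^2_{1/2}\times(H^2_{1/2}\cap\phi^\perp)\times\R$ to $L^2_{1/2}$. Thus, for $n\leq N$, the coefficients $a_n,b_n\in H^2_{1/2}$ and $\chi_n$ are polynomials in $\sigma_1,\dots,\sigma_n$ that are analytic in $(\mu,\nu)$ near $0$.

Let $\mathcal M=\sum\mathcal M_nz^n:=\int(a^2-\nu b^2)\,dx$. By \eqref{eq:adiabatic},
\[
 z\partial_z\mathcal M=2\chi\int a\phi\,dx.
\]
Hence $\chi_1,\dots,\chi_N$ vanish if $\mathcal M_1,\dots,\mathcal M_N$ do.

\proofstep{2}{The choice of $\Omega$ and $\sigma$}
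At $\mu=\nu=0$ we have $a=(1+\sigma)^{1/2}Q((1+\sigma)^{1/2}x)$, so $\mathcal M=m_Q$. Therefore
\[
 \mathcal M_n=\Xi(\mu,n^2\nu)\,\sigma_n+\Pi_n(\mu,\nu;\sigma_1,\dots,\sigma_{n-1}),
\]
where $\Pi_1=0$ and $\Pi_n(0,0;\cdot)=0$. Here $\Xi(\mu,\nu)=2\langle\phi,a_1\rangle$, computed with $\sigma_1=1$, so that $L_+a_1+\nu b_1=-\phi$.

By \eqref{eq:mass}, $\Xi(\mu,0)=\mu\,dm/d\mu$. At $\mu=\nu=0$, \eqref{eq:Lambda} gives $a_1=\frac12\Lambda Q$ and $b_1=\frac18r^2Q+cQ$. Hence $\partial_\nu\Xi(0,0)=\langle\Lambda Q,b_1\rangle=-\frac18\|xQ\|_2^2$, and
\[
 \Xi(\mu,\nu)=\tfrac23\|Q\|_6^6\,\mu-\tfrac18\|xQ\|_2^2\,\nu+O(\mu^2+\nu^2).
\]
Take $\sigma_1=1$ and define $\nu=\Omega^2$ by $\Xi(\mu,\nu)=0$. This produces the eigenvalues $\pm\Omega$. With the double eigenvalue $0$, they exhaust the spectral subspace of dimension four that continues the generalized kernel at $Q$.

For $2\leq n\leq N$ we have
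\[
 \Xi(\mu,n^2\nu)=\tfrac23\|Q\|_6^6(1-n^2)\mu+O(\mu^2),\qquad \Pi_n=O(\mu).
\]
We can therefore solve $\mathcal M_n=0$ successively with $\sigma_n=O(1)$ as $\mu\to0$. The resulting $\bw_n$ are the unique $L^2$ solutions of \eqref{eq:hier}, since $n\Omega$ is not an eigenvalue.

\proofstep{3}{The coefficient of the tail}
Write $[\cdot]_N$ for the coefficient of $z^N$. By \eqref{eq:tail} and \eqref{eq:series},
\[
 2\pi\beta(\bw_N)=-\int j_{N\Omega}\,\bigl[e^{-\Theta}f(a^2-\nu b^2)(a-\Omega b)\bigr]_N\,dx.
\]
The coefficients of $a$ and $b$ are bounded in $H^2_{1/2}$, and $\Omega^n[e^{-\Theta}]_n\to(-1)^n/n!$. Also $j_{N\Omega}\to I_0(r)$ in $L^2_{-3/2}$. Consequently
\[
 2\pi\,\Omega^N\beta(\bw_N)\longrightarrow\frac{(-1)^N}{N!}\int I_0(r)Q^3\,dx\neq0\qquad(\mu\to0).\qedhere
\]
\end{proof}

\section{Eigenvalue branches}\label{sec:branches}

\subsection{Embedded eigenvalues and the ends of the branches}
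\begin{lemma}\label{lem:Z}
The set $\cZ$ has no accumulation point in $[0,3/16)\times(0,\infty)$. At each point of $\cZ$ we have $\partial_\tau(\alpha,\beta)\neq0$.
\end{lemma}
\begin{proof}
Let $(\mu,\tau)\in\cZ$. Then $\mu>0$ by Proposition~\ref{prop:cubic}, and $\br=(U,V)$ is an eigenfunction. Pair the equation $\cL(\tau)\partial_\tau\br=-\sigma_3\br$ with $\br$ and use \eqref{eq:krein}. This gives
\begin{equation}\label{eq:transversal}
 2\pi\,\br(0)\cdot\partial_\tau\bd=\|V\|_2^2-\|U\|_2^2>0.
\end{equation}
Since $\Psi=0$ at this point, $\partial_\tau\Psi$ is a tame solution of the homogeneous system. Its value at $r=0$ is nonzero and orthogonal to $\partial_\tau\bd$. By \eqref{eq:transversal} it is not a multiple of $\br$, so $\partial_\tau(\alpha,\beta)\neq0$.

By \eqref{eq:transversal} again, $\cZ$ lies locally on the graph of an analytic function of $\mu$. Hence a point of $\cZ$ is either isolated or interior to an arc of $\cZ$. Suppose that an arc exists, and continue it as far as possible toward smaller $\mu$, say down to $\mu_a$. Along it $\tau$ is bounded, by Lemma~\ref{lem:ode}(iv). Let $\tau_a$ be a limit point of $\tau$ as $\mu\downarrow\mu_a$.

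If $\mu_a>0$, then $\tau_a>0$, because the eigenvalue $0$ has constant multiplicity. The arc then continues past $\mu_a$, a contradiction. If $\mu_a=0$, then $\tau_a=0$ by Proposition~\ref{prop:cubic}. Thus $\br$ is the slow mode for some arbitrarily small $\mu$. But $\beta(\br)=0$, contrary to Lemma~\ref{lem:slow} with $N=1$.
\end{proof}

The eigenvalues of $\cH$ in the gap are real for real $\mu$, so their Puiseux expansions in $\mu$ are power series \cite[Chapters II and VII]{Kato}. Each eigenvalue in $(0,1)$ therefore lies on a \emph{branch}, that is, an analytic eigenvalue function $\Omega(\mu)\in(0,1)$ on a maximal open subinterval of $(0,3/16)$. There are countably many branches.

Let $\mu_b$ be the left end of the interval of a branch. If $\mu_b>0$, then $\Omega$ cannot accumulate in $[0,1)$ as $\mu\downarrow\mu_b$, for the reasons just used. Thus $\Omega\to1$, and we say that the branch is \emph{born} at $\mu_b$. If $\mu_b=0$, then \eqref{eq:D} and Proposition~\ref{prop:cubic} exclude limit points in $(0,1]$. In that case the branch is the one in Lemma~\ref{lem:slow}, and we call it the \emph{slow branch}.

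\subsection{Behavior at a point of birth}
Near $(\mu_b,1)$ we use the variables $s:=\mu-\mu_b>0$ and $y:=1-\tau>0$, and we put $\lambda:=\frac12\log y$. A branch born at $\mu_b$ is a function $y(s)\to0$ along which $D=\alpha+\beta\lambda$ vanishes. We write $O(s^\infty)$ for a quantity that is $O(s^n)$ for every $n$.

\begin{lemma}\label{lem:birth}
Let $\mu_b>0$.
\begin{enumerate}
\item[(i)] A branch born at $\mu_b$ is not of the form $y_0(s)+O(s^\infty)$ with $y_0$ a nonzero convergent Puiseux series.
\item[(ii)] If a function analytic near $(\mu_b,1)$ vanishes along such a branch, it vanishes identically.
\item[(iii)] At most two branches are born at $\mu_b$. If there are two, one of them is $O(s^\infty)$ and the other is not.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Otherwise $\alpha(s,y_0)+\frac12\beta(s,y_0)\log y_0=O(s^\infty)$. Now $\log y_0$ equals $c\log s$ plus a Puiseux series, with $c>0$. Hence $\alpha$ and $\beta$ both vanish on the curve $y=y_0(s)$. This curve lies in $\cZ$, contrary to Lemma~\ref{lem:Z}.

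(ii) Otherwise the branch is itself a convergent Puiseux series, by the theorems of Weierstrass and Puiseux. This contradicts (i).

(iii) Put $\alpha_0(s):=\alpha(s,0)$ and $\beta_0(s):=\beta(s,0)$. The function $\mu\mapsto\beta(\mu,1)$ is analytic and nonzero at $\mu=0$, so $\beta_0$ vanishes to finite order. Fix $n$ larger than this order.

In the region $y\leq s^n$,
\[
 D=\alpha_0+\beta_0\lambda+o(\beta_0),\qquad \partial_\lambda D=\beta_0(1+o(1)).
\]
Thus $D(s,\cdot)$ has at most one zero there, and at a zero $\lambda=-\alpha_0/\beta_0+o(1)$. Since $\lambda\to-\infty$, the meromorphic function $\alpha_0/\beta_0$ must have a pole, and $y\leq e^{-c/s}$. By continuity, each branch satisfies either $y\leq e^{-c/s}$ for all small $s$, or $y>s^n$ for all small $s$.

It remains to show that there is at most one small zero with $y>s^n$. In that region $|\lambda|\lesssim|\log s|$, so $(s+y)\lambda=o(1)$ as $(s,y)\to0$. If $(\alpha,\beta)(0,0)\neq0$, then $D$ has no zero there. Otherwise Lemma~\ref{lem:Z} shows that
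\[
 w:=\partial_y\alpha(0,0)+\lambda\,\partial_y\beta(0,0)
\]
has a fixed sign and $|w|\gtrsim1$. We then have
\[
 D=\alpha_0+\beta_0\lambda+yw(1+o(1)),\qquad
 \partial_yD=w(1+o(1))+\frac{\beta_0}{2y}.
\]
The ratio $\alpha_0/\beta_0$ is either bounded or at least $c/s$ in size, so $|\alpha_0+\beta_0\lambda|\gtrsim|\beta_0\lambda|$. At a zero of $D$ it follows that $\beta_0/y=O(w/\lambda)=o(w)$. Thus $\partial_yD$ has the sign of $w$ at every zero in the region, and there is at most one.
\end{proof}

\begin{proposition}\label{prop:indep}
Distinct branches $\Omega_1,\dots,\Omega_J$ and the constant $1$ satisfy no nontrivial linear relation with constant coefficients on any interval.
\end{proposition}
\begin{proof}
Suppose that $\sum_jn_j\Omega_j=n_0$ with $n_j\neq0$ for $1\leq j\leq J$. The relation persists down to the largest left endpoint $\mu_b$ of these branches. If $\mu_b=0$, only the slow branch occurs, and it is not constant.

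If $\mu_b>0$, the branches not born at $\mu_b$ are analytic there. Hence a nontrivial combination of the functions $y_j(s)$ born at $\mu_b$ is analytic at $s=0$. If one of them is not $O(s^\infty)$, parts (iii) and (i) of Lemma~\ref{lem:birth} give a contradiction. Otherwise there is only one of them. It is then positive, analytic, and $O(s^\infty)$, which is impossible.
\end{proof}

\section{The Fermi golden rule}\label{sec:fgr}
Fix a branch $\Omega$ and an integer $N\geq2$. Call $\mu$ \emph{regular} if $(\mu,n\Omega)\notin\cZ$ for $1\leq n\leq N$, and $n\Omega$ is neither $1$ nor an eigenvalue for $2\leq n\leq N$. The other points of the interval of the branch are isolated. This follows from Lemma~\ref{lem:Z} and Proposition~\ref{prop:indep}. Near a point where $n\Omega=1$ we also use that a nonzero function $g_1(\mu)+g_2(\mu)\log|\mu-\mu_1|$, with $g_1,g_2$ analytic, has no zeros accumulating at $\mu_1$.

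At a regular $\mu$, a \emph{chain} is a tame solution $(\bw_1,\dots,\bw_{N-1})$ of \eqref{eq:hier} such that $\bw_1=\Psi(\mu,\Omega)$ and $\bw_n\in L^2$ whenever $n\Omega<1$. For a chain we define
\begin{equation}\label{eq:Gamma}
 \Gamma_N:=\int G_N\cdot\Psi(\mu,N\Omega)\,dx.
\end{equation}
If $(N-1)\Omega<1$, the chain is unique and $\Gamma_N=\Gamma_N(\mu)$. If in addition $N\Omega>1$, this is the golden rule coefficient of the mode.

\subsection{A three-wave interaction}
The term of $G_N$ that contains $\bw_{N-1}$ is $\mathcal Q(\bw_1,\bw_{N-1})$ if $N\geq3$, and $G_2=\frac12\mathcal Q(\bw_1,\bw_1)$. Here $\mathcal Q$ is a symmetric bilinear map whose coefficients are polynomials in $\phi$ without constant term. At $\mu=0$,
\[
 \mathcal Q(\bw,\widetilde\bw)=2Q\,\bigl(U\widetilde U+U\widetilde V+V\widetilde U,\ V\widetilde V+U\widetilde V+V\widetilde U\bigr).
\]
By Lemma~\ref{lem:ode}(ii), the function
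\[
 \mathcal T(\mu,\tau):=\int\mathcal Q\bigl(\Psi(\mu,\tau),\Psi(\mu,(N-1)\tau)\bigr)\cdot\Psi(\mu,N\tau)\,dx
\]
is analytic on $[0,3/16)\times(9/10,\infty)$.

\begin{lemma}\label{lem:three}
For all large $\tau$ we have $\mathcal T(0,\tau)\neq0$.
\end{lemma}
\begin{proof}
Let $\ell_1^2=\tau-1$, $\ell_2^2=(N-1)\tau-1$, and $\ell_3^2=N\tau-1$. By Lemma~\ref{lem:ode}(iv), $\mathcal T(0,\tau)$ is a nonzero multiple of
\[
 \int Q\prod_{i=1}^3J_0(\ell_ir)\,dx+O(\tau^{-5/4})
 =2\pi\int\widehat Q\,d(\nu_1*\nu_2*\nu_3)+O(\tau^{-5/4}),
\]
where $\nu_i$ is the uniform probability measure on the circle $|\xi|=\ell_i$.

The measure $\nu_1*\nu_2$ has a smooth positive density on the annulus $\ell_2-\ell_1<|\xi|<\ell_2+\ell_1$. After rescaling by $\sqrt\tau$, the circle of radius $\ell_3$ stays in a compact part of this annulus. Hence, on a ball $|\xi|\leq c\sqrt\tau$, the density of $\nu_1*\nu_2*\nu_3$ is
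\[
 \tau^{-1}\bigl(c_N+O(\tau^{-1/2}\langle\xi\rangle)\bigr),\qquad c_N>0.
\]
Since $\widehat Q$ decays rapidly, the expression above equals $4\pi^2c_NQ(0)\tau^{-1}+O(\tau^{-5/4})$.
\end{proof}

\subsection{Continuation along a branch}
\begin{theorem}[Golden rule]\label{thm:fgr}
For every branch $\Omega$ and every $N\geq2$, the function $\Gamma_N$ is meromorphic on $\{\mu:(N-1)\Omega(\mu)<1\}$ and does not vanish identically on any interval.
\end{theorem}
\begin{proof}
We use induction on $N$. Say that a regular $\mu$ is \emph{silent} if $\Gamma_N=0$ for every chain at $\mu$.

\proofstep{1}{Local description of the chains}
Fix $\mu_1$ in the interval of the branch. Call $n$ \emph{closed} if $n\Omega(\mu_1)<1$, and \emph{open} otherwise. For a small $\epsilon>0$ we seek
\[
 \bw_n\in H^2_{1-\epsilon}\times H^2_{4\epsilon}\quad(n\text{ closed}),\qquad
 \bw_n\in H^2_{1-\epsilon}\times H^2_{-\epsilon}\quad(n\text{ open}).
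\]
The two components of $G_n$ consist of coefficients of $\sU^2\sV,\sU^3\sV^2$ and of $\sU\sV^2,\sU^2\sV^3$, respectively. Hence $G_n\in L^2_1\times L^2_{1/2}$ in all cases, and $G_n\in L^2_1\times L^2_1$ if $n-1$ is closed. If $N-1$ is open, then $N\Omega>1$ near $\mu_1$ and $\Psi(\mu,N\Omega)$ is bounded. In both cases \eqref{eq:Gamma} converges.

The eigenfunction $\bw_1$ is analytic in $\mu$ with values in the first of these spaces. This follows from Lemma~\ref{lem:ode}(ii) on inverting the constant coefficient part of its equation. For closed $n\geq2$, the operator $\cL(n\Omega)$ has index $0$ and is injective at regular $\mu$. For open $n$, it has index $1$ and its kernel at regular $\mu$ is spanned by $\Psi(\mu,n\Omega)$. By the analytic Fredholm theorem it has, in both cases, a right inverse $\mathcal S_n(\mu)$ that is meromorphic near $\mu_1$. The solutions of \eqref{eq:hier} in these spaces are therefore
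\[
 \bw_n=\mathcal S_nG_n\quad(n\text{ closed}),\qquad
 \bw_n=\mathcal S_nG_n+t_n\Psi(\mu,n\Omega)\quad(n\text{ open}),
\]
with free parameters $t_n\in\mathbb C$. The integral \eqref{eq:Gamma} becomes a polynomial $\mathcal P(\mu;t)$ in these parameters, with coefficients meromorphic near $\mu_1$. If $N-1$ is closed, there are no parameters, which proves the first assertion.

\proofstep{2}{Silence propagates}
We claim that the regular points on one given side of $\mu_1$, close to $\mu_1$, are all silent if and only if $\mathcal P\equiv0$. The solutions in Step~1 are exactly the chains, unless some $n\in[2,N-1]$ satisfies $n\Omega(\mu_1)=1$ and $n\Omega<1$ on the given side. The claim is clear except in that case.

In that case the chains are the solutions for which $V_n$ decays. Put $L:=\log\sqrt{1-n\Omega}$, and evaluate $\alpha,\beta$ at $(\mu,n\Omega)$. By \eqref{eq:tail}, decay means
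\[
 t_n=t_n^*:=-\frac{\alpha(\mathcal S_nG_n)+\beta(\mathcal S_nG_n)L}{\alpha+\beta L}.
\]
The four coefficients of this M\"obius function of $L$ are meromorphic near $\mu_1$. By \eqref{eq:green}, its determinant is $\pm\Gamma_n/(2\pi)$. This is not identically zero, by the induction hypothesis.

Now $L$ equals $c\log|\mu-\mu_1|$ plus an analytic function, with $c>0$. It is therefore transcendental over the field of germs of meromorphic functions at $\mu_1$, and so is $t_n^*$. If $\mathcal P$ vanishes at $t_n=t_n^*$ for all values of the other parameters, it must be the zero polynomial. The converse is obvious, so the claim holds.

Suppose now that $\Gamma_N$ vanishes on an interval where $(N-1)\Omega<1$. By the claim and connectedness, the regular points of the whole branch, apart from isolated ones, are silent.

\proofstep{3}{The left end of the branch}
Let $\Omega$ be the slow branch and let $\mu$ be small. Then $N\Omega<1$, and the $L^2$ solution $\bw_N$ of \eqref{eq:hier} satisfies $\alpha(\bw_N)=-\beta(\bw_N)\log\sqrt{1-N\Omega}$. By \eqref{eq:green},
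\[
 \Gamma_N=2\pi D(\mu,N\Omega)\,\beta(\bw_N).
\]
Both factors are nonzero by Lemma~\ref{lem:slow}, a contradiction.

Otherwise the branch is born at some $\mu_b>0$, and $2\Omega>1$ near $\mu_b$. If $N=2$, then $\Gamma_2=\frac12\mathcal T(\mu,\Omega)$. If $N\geq3$, adding $\Psi(\mu,(N-1)\Omega)$ to $\bw_{N-1}$ gives another chain and changes $\Gamma_N$ by $\mathcal T(\mu,\Omega)$. In both cases $\mathcal T$ vanishes along the branch near $\mu_b$. By Lemma~\ref{lem:birth}(ii), $\mathcal T\equiv0$. This contradicts Lemma~\ref{lem:three}.
\end{proof}

\begin{corollary}\label{cor:generic}
There is a countable set $\mathcal E\subset(0,3/16)$ such that the following hold for $\mu\in(0,3/16)\setminus\mathcal E$.
\begin{enumerate}
\item[(S1)] We have $\bd(\mu,\tau)\neq0$ for all $\tau>0$, and $\beta(\mu,1)\neq0$. The positive eigenvalues $\Omega_1,\dots,\Omega_J$ of $\cH$ are finite in number, simple, and less than $1$.
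\item[(S2)] The numbers $1,\Omega_1,\dots,\Omega_J$ are linearly independent over $\mathbb Q$.
\item[(S3)] For each $j$, the coefficient $\Gamma_{N_j}$ of the mode $\Omega_j$ is nonzero, where $N_j:=\lfloor1/\Omega_j\rfloor+1$.
\end{enumerate}
\end{corollary}
\begin{proof}
The first sentence of (S1) fails for only countably many $\mu$, by Lemma~\ref{lem:Z} and Proposition~\ref{prop:cubic}. It implies the second. Indeed, the eigenfunctions are multiples of $\Psi$, the eigenvalues are semisimple, and the zeros of $D(\mu,\cdot)$ cannot accumulate at $1$. Each possible failure of (S2) or (S3) is the vanishing of one of countably many nonzero meromorphic functions, by Proposition~\ref{prop:indep} and Theorem~\ref{thm:fgr}.
\end{proof}

\section{Spacetime bounds for the radiation}\label{sec:rad}
Fix $\mu\in(0,3/16)\setminus\mathcal E$. Constants may depend on $\mu$. If $J=0$, the variables $z$ and $\zeta$ below are absent. Put $\varrho:=\langle x\rangle^{-4}$ and
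\[
 \|w\|_{\sX^0}:=\|\varrho w\|_2,\qquad
 \|w\|_{\sX^1}:=\|\varrho w\|_2+\|\varrho\nabla w\|_2,\qquad
 \|g\|_\sY:=\|\varrho^{-1}g\|_2.
\]
Let $P$ be the spectral projection of $\cH$ associated with $0,\pm\Omega_1,\dots,\pm\Omega_J$. It has rank $2J+2$ and a real, smooth, exponentially decaying kernel. It commutes with $\sigma_1$, and its transpose is $\sigma_3P\sigma_3$. We define a real-linear projection $P_d$ by $P(\eta,\bar\eta)=(P_d\eta,\overline{P_d\eta})$.

\subsection{The refined profile}
Let $K:=\max_jN_j$. For $\bm\in\mathbb Z^J$ put $\lambda_\bm:=\sum_jm_j\Omega_j$. Let $z^\bm$ be the product of the factors $z_j^{m_j}$ for $m_j\geq0$ and $\bar z_j^{-m_j}$ for $m_j<0$. The \emph{channels} are the indices with $\sum|m_j|\leq K$ and $\lambda_\bm>1$. They have degree at least two, and their frequencies are distinct by (S2). For each channel choose a real pair $\bq_\bm\in C_c^\infty$ with $\int\bq_\bm\cdot\Psi(\mu,\lambda_\bm)\,dx=1$.

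\begin{lemma}\label{lem:profile}
For some $\epsilon>0$ there is a polynomial $\Phi(\omega,z)$ in $(z,\bar z)$ with real coefficients in $H^2_\epsilon$. There are also real polynomials $\widetilde\Omega_j$ and $c_\bm$ in $|z_1|^2,\dots,|z_J|^2$. All depend smoothly on $\omega$ near $1$ and have the following properties.

We have $\Phi(\omega,0)=\phi_\omega$ and $\widetilde\Omega_j=\Omega_j+O(|\omega-1|+|z|^2)$. The derivatives of $e^{i\theta}\Phi$ in $(\theta,\omega,\re z,\im z)$ at $(0,1,0)$ form a basis of the range of $P_d$. With $\zeta_\bm:=z^\bm c_\bm$, the residual
\[
 \mathcal R:=(-\Delta+\omega)\Phi+F(\Phi)+\sum_j\widetilde\Omega_j(z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j})\Phi
\]
satisfies, for $(\omega,z)$ near $(1,0)$,
\begin{equation}\label{eq:residual}
 (\mathcal R,\overline{\mathcal R})=\sum_\bm\bigl(\zeta_\bm\bq_\bm+\bar\zeta_\bm\sigma_1\bq_\bm\bigr)+O_{H^2_\epsilon}(|z||\zeta|),
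 \qquad |z|^K\lesssim|\zeta|.
\end{equation}
\end{lemma}
\begin{proof}
Let $\cL_\omega(\tau)$ be the analogue of $\cL(\tau)$ at $\phi_\omega$, and let $\Omega_j(\omega)$ be the continuations of the eigenvalues. Write $\Phi=\sum z^{\mathbf a}\bar z^{\mathbf b}\Phi_{\mathbf{ab}}$, with degree at most $K$. For the linear terms take the eigenfunctions, normalized to equal $\Psi(\mu,\Omega_j)$ at $\omega=1$.

We proceed by induction on the degree. With $\bm=\mathbf a-\mathbf b$, the coefficient of $z^{\mathbf a}\bar z^{\mathbf b}$ in $(\mathcal R,\overline{\mathcal R})$ is
\[
 \cL_\omega\Bigl(\sum_jm_j\Omega_j(\omega)\Bigr)(\Phi_{\mathbf{ab}},\Phi_{\mathbf{ba}})
\]
plus terms already determined. If $\bm$ is the $j$th unit vector $\mathbf e_j$, there is in addition a new coefficient of $\widetilde\Omega_j$, multiplied by $\sigma_3$ applied to the $j$th eigenfunction. By the symmetry $\mathbf a\leftrightarrow\mathbf b$, we may assume $\lambda_\bm\geq0$. By (S2), there are four cases.

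If $\bm=0$, we invert $L_+$. If $\bm=\mathbf e_j$, the additional term is transversal to the range by \eqref{eq:krein}, and we choose its coefficient to make the equation solvable. If $\lambda_\bm\in(0,1)$ is not an eigenvalue, the operator is invertible. If $\lambda_\bm>1$, then (S1) and Lemma~\ref{lem:ode} show that $\cL(\lambda_\bm):H^2_\epsilon\to L^2_\epsilon$ is injective and that its range is the annihilator of $\Psi(\mu,\lambda_\bm)$. We can then reduce the coefficient to a unique multiple of $\bq_\bm$. These statements persist for $\omega$ near $1$.

This gives the expansion in \eqref{eq:residual} with error $O(|z|^{K+1})$. The coefficients of the pure powers $z_j^n$, $n<N_j$, form the chain of the mode $\Omega_j$ at $\omega=1$. Hence $c_{N_j\mathbf e_j}=-\Gamma_{N_j}$ at $(\omega,z)=(1,0)$. By (S3), $|z_j|^{N_j}\lesssim|\zeta|$ for each $j$, and \eqref{eq:residual} follows.
\end{proof}

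\subsection{Modulation}
Let $u$ be a radial solution of \eqref{eq:nls} with $\delta:=\|u(0)-\phi\|_{H^1}$ small. By \eqref{eq:orbital} and the implicit function theorem, there are $C^1$ parameters such that, for all $t$,
\begin{equation}\label{eq:decomp}
 u=e^{i\theta}\bigl(\Phi(\omega,z)+\eta\bigr),\qquad P_d\eta=0,\qquad
 |\omega-1|+|z|+\|\eta\|_{H^1}\lesssim\delta.
\end{equation}
Put $\varpi:=\dot\theta-1$ and $v_j:=\dot z_j-i\widetilde\Omega_jz_j$. Substitution in \eqref{eq:nls} gives
\begin{equation}\label{eq:eta}
 i\partial_t\eta=(-\Delta+1+\varpi+A)\eta+B\bar\eta+F(\eta)+g,\qquad
 g:=\mathcal N+\mathcal R-i\,\mathrm{Mod},
\end{equation}
where
\begin{align*}
 \mathrm{Mod}&:=(\dot\theta-\omega)i\Phi+\dot\omega\,\partial_\omega\Phi+\sum_j(v_j\partial_{z_j}+\bar v_j\partial_{\bar z_j})\Phi,\\
 \mathcal N&:=F(\Phi+\eta)-F(\Phi)-A\eta-B\bar\eta-F(\eta).
\end{align*}
Each term of $\mathcal N$ has an exponentially decaying factor. It is either linear in $\eta$ with a coefficient of size $\delta$, or of degree between two and four in $\eta$. By Sobolev embedding, $\|\mathcal N\|_\sY\lesssim\delta\|\eta\|_{\sX^1}$.

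Let $\mathfrak m:=|\dot\theta-\omega|+|\dot\omega|+|v|$. Multiply \eqref{eq:eta} by $-i$ and apply $P_d$. The time derivative and the linearized operator drop out, leaving
\[
 P_d\mathrm{Mod}=-P_d\bigl(i\mathcal R+i\varpi\eta+iF(\eta)+i\mathcal N\bigr).
\]
By Lemma~\ref{lem:profile}, $\|P_d\mathrm{Mod}\|_\sY\sim\mathfrak m$ and $\|(1-P_d)\mathrm{Mod}\|_\sY\lesssim\delta\mathfrak m$. It follows that
\begin{equation}\label{eq:mod}
 \mathfrak m\lesssim|\zeta|+\delta\|\eta\|_{\sX^1},\qquad |\varpi|\lesssim\delta.
\end{equation}
With $\widetilde\bq_\bm:=\sigma_3(1-P)\sigma_3\bq_\bm$, we also obtain
\begin{equation}\label{eq:g}
 (g,\bar g)=\sum_\bm\bigl(\zeta_\bm\widetilde\bq_\bm+\bar\zeta_\bm\sigma_1\widetilde\bq_\bm\bigr)
 +O_\sY\bigl(\delta|\zeta|+\delta\|\eta\|_{\sX^1}\bigr).
\end{equation}
The factors $c_\bm$ are constant along the flow $\dot\omega=v=0$, and each channel has degree at least two. Hence
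\begin{equation}\label{eq:zeta}
 |\dot\zeta_\bm-i\lambda_\bm\zeta_\bm|\lesssim\delta\bigl(|\zeta|+\|\eta\|_{\sX^1}\bigr).
\end{equation}

\subsection{The linear response}
The free resolvent in the plane is unbounded at its threshold, so we compare with a damped operator. A repulsive potential plays this role in \cite{CT}.

\begin{lemma}\label{lem:resolvent}
For $\tau\in\R$, the operator $R(\tau):=(-\Delta+1+\tau-i\varrho^2-i0)^{-1}$ is compact from $\sY$ to $\sX^0$. It is norm continuous in $\tau$ and tends to zero as $|\tau|\to\infty$. Let $w=R(\tau)g$ and $h:=g+i\varrho^2w$. If $\tau\neq-1$, then $w=(-\Delta+1+\tau-i0)^{-1}h$. If $\tau=-1$, then $\int h=0$ and $w=c-\frac1{2\pi}\log|\cdot|*h$ for some constant $c$.
\end{lemma}

The proof is in Appendix~\ref{app:proofs}. Define
\begin{gather*}
 \mathbf R(\tau):=\operatorname{diag}\bigl(R(\tau),\overline{R(-\tau)}\bigr),\qquad
 \cV:=\begin{pmatrix}A&B\\B&A\end{pmatrix}-i\sigma_3P,\\
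 \mathcal B(\tau):=1+\mathbf R(\tau)(\cV+i\sigma_3\varrho^2).
\end{gather*}
The term $-i\sigma_3P$ vanishes on $(\eta,\bar\eta)$. Its purpose is to move the eigenvalues off the real axis. We write $D_t:=-i\partial_t$. The treatment of the phase in part (iii) below follows an idea of Beceanu \cite{Beceanu}.

\begin{proposition}\label{prop:response}
\leavevmode
\begin{enumerate}
\item[(i)] The operator $\mathcal B(\tau)$ is invertible on $\sX^0$ for every $\tau\in\R$. The function $\mathcal G(\tau):=\mathcal B(\tau)^{-1}\mathbf R(\tau)$ is bounded and continuous with values in the operators from $\sY$ to $\sX^0$.
\item[(ii)] For a channel $\bm$ put $(U_\bm,V_\bm):=\mathcal G(\lambda_\bm)\widetilde\bq_\bm$ and $(h_\bm,h_\bm^*):=\widetilde\bq_\bm-\cV(U_\bm,V_\bm)$. Then
\[
 \mathfrak F_\bm:=-\im\int\bigl(\overline{U_\bm}h_\bm+V_\bm\overline{h_\bm^*}\bigr)dx>0.
\]
\item[(iii)] Let $\varepsilon>0$, and let $\varpi(t)$ be real with $\|\varpi\|_\infty$ small depending on $\varepsilon$. Let $S\in L^2_t\sY$ be supported in $[0,T]$, and let $w$ solve
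\[
 i\partial_tw=(-\Delta+1+\varpi)w+S,\qquad w=0\ \text{ for }t\leq0.
\]
Then $\bw:=(w,\bar w)$ and $\mathbf g:=(S,\bar S)-\cV\bw$ satisfy
\[
 \|\bw+\mathcal G(D_t)\mathbf g\|_{L^2_t\sX^0}\leq\varepsilon\|\mathbf g\|_{L^2_t\sY}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
(i) The operator $\mathcal B(\tau)-1$ is compact, continuous in $\tau$, and small at infinity. It suffices to prove injectivity. Since $\mathcal B(-\tau)=\sigma_1\overline{\mathcal B(\tau)}\sigma_1$, we may assume $\tau\geq0$.

Let $\bw=(U,V)$ be in the kernel. By Lemma~\ref{lem:resolvent}, $\bw$ is obtained by applying the free resolvents to the exponentially decaying pair $-\cV\bw$. In particular $(\cH+\tau-iP)\bw=0$. Applying $P$ gives $P\bw=0$, because the eigenvalues of $\cH$ are real. Thus $\bw$ is a tame solution of $\cL(\tau)\bw=0$.

If $\tau<1$, then $\bw\in L^2$, so $\bw=P\bw=0$. If $\tau\geq1$, then $\bw$ is a multiple of $\Psi$. For $\tau=1$, the function $V$ is bounded while $\beta(\mu,1)\neq0$, so $\bw=0$. For $\tau>1$, the tail of $V$ is a multiple of a Hankel function, whereas the tail of $\Psi$ is real and nonzero. Again $\bw=0$.

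(ii) Put $\ell:=\sqrt{\lambda_\bm-1}$. By Lemma~\ref{lem:resolvent},
\[
 U_\bm=(-\Delta+1+\lambda_\bm)^{-1}h_\bm,\qquad V_\bm=(-\Delta-\ell^2+i0)^{-1}h_\bm^*.
\]
Hence $\mathfrak F_\bm=\pi^2|\widehat{h_\bm^*}(\ell)|^2$. As in (i), $P(U_\bm,V_\bm)=0$ and $\cL(\lambda_\bm)(U_\bm,V_\bm)=\widetilde\bq_\bm$.

If $\mathfrak F_\bm=0$, then $V_\bm$ decays exponentially, and \eqref{eq:green} gives $\int\widetilde\bq_\bm\cdot\Psi(\mu,\lambda_\bm)=0$. But $P\Psi(\mu,\lambda_\bm)=0$, so this integral equals $\int\bq_\bm\cdot\Psi(\mu,\lambda_\bm)=1$.

(iii) By Lemma~\ref{lem:free}, $w\in L^2_t\sX^0$. Let $b(t):=\int_0^t\varpi$. Write the equation for $e^{ib}w$ with the damping term $-i\varrho^2$ on one side, and take the Laplace transform in time. This gives
\[
 w=-e^{-ib}R(D_t)e^{ib}(S+i\varrho^2w).
\]
By Lemma~\ref{lem:resolvent}, $R$ is a uniform limit of operator-valued functions in $C_c^\infty(\R)$. Conjugation by $e^{ib}$ does not change the norm of the approximation error. For an approximant with convolution kernel $\mathcal K(t)$, conjugation changes the operator by at most $\|\varpi\|_\infty\int|t|\,\|\mathcal K(t)\|\,dt$. Hence $e^{-ib}R(D_t)e^{ib}\to R(D_t)$ in norm from $L^2_t\sY$ to $L^2_t\sX^0$ as $\|\varpi\|_\infty\to0$. Consequently
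\[
 \|\mathcal B(D_t)\bw+\mathbf R(D_t)\mathbf g\|_{L^2_t\sX^0}\leq o(1)\bigl(\|\bw\|_{L^2_t\sX^0}+\|\mathbf g\|_{L^2_t\sY}\bigr).
\]
Apply $\mathcal B(D_t)^{-1}$ and absorb the term containing $\bw$.
\end{proof}

\subsection{Global bounds}
\begin{proposition}\label{prop:bounds}
If $\delta$ is sufficiently small, then on $[0,\infty)$
\[
 \|\zeta\|_{L^2_t}+\|\eta\|_{L^2_t\sX^1}+\|\eta\|_{L^{8/3}_tL^8_x}\lesssim\delta.
\]
\end{proposition}
\begin{proof}
Denote these three norms on $[0,T]$ by $Z$, $X$, and $Y$. They are finite and continuous in $T$. It suffices to prove the bound, with a constant independent of $T$, under the assumption $Y\leq1$. We extend $\zeta$ and $\varpi$ by zero outside $[0,T]$.

\proofstep{1}{The localized norm of $\eta$}
As in \cite[Section~4.3]{YZL}, H\"older's inequality and the bound $\|\eta\|_{16}^4\lesssim\|\nabla\eta\|_2^2\|\eta\|_8^2$ give
\begin{equation}\label{eq:F}
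 \|F(\eta)\|_{L^{4/3}_tW^{1,4/3}_x}\lesssim\delta Y^2\leq\delta.
\end{equation}
On $[0,T]$ write $\eta=\eta_1+w$, where
\[
 i\partial_t\eta_1=(-\Delta+1+\varpi)\eta_1+F(\eta),\qquad \eta_1(0)=\eta(0).
\]
Then $w$ is the solution in Proposition~\ref{prop:response}(iii) with source $S:=\mathbf 1_{[0,T]}(A\eta+B\bar\eta+g)$. By Lemma~\ref{lem:free} and \eqref{eq:F}, the norms of $\eta_1$ in $L^\infty_tH^1$, $L^2_t\sX^1$, and $L^{8/3}_tL^8_x$ are $O(\delta)$. In view of \eqref{eq:decomp},
\begin{equation}\label{eq:wT}
 \|w(T)\|_2\lesssim\delta,\qquad \|w\|_{L^2((T,\infty);\sX^0)}\lesssim\delta.
\end{equation}
Since $P(\eta,\bar\eta)=0$, we have
\[
 \mathbf g=\mathbf 1_{[0,T]}\bigl((g,\bar g)+\cV(\eta_1,\bar\eta_1)\bigr)-\mathbf 1_{(T,\infty)}\cV\bw.
\]
By \eqref{eq:g} and \eqref{eq:wT},
\begin{equation}\label{eq:gT}
 \mathbf g=\sum_\bm\bigl(\zeta_\bm\widetilde\bq_\bm+\bar\zeta_\bm\sigma_1\widetilde\bq_\bm\bigr)+O_{L^2_t\sY}\bigl(\delta(1+X+Z)\bigr).
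\end{equation}
Proposition~\ref{prop:response} bounds $\|w\|_{L^2_t\sX^0}$, and hence $\|S\|_{L^2_t\sY}$, by $C(Z+\delta+\delta X)$. Lemma~\ref{lem:free} gives the same bound for $\|w\|_{L^2_t\sX^1}$ and $\|w\|_{L^{8/3}_tL^8_x}$. After absorbing $\delta X$, we obtain
\begin{equation}\label{eq:XY}
 X+Y\lesssim Z+\delta.
\end{equation}

\proofstep{2}{Separation of the channels}
By \eqref{eq:zeta} and \eqref{eq:XY}, the function $(\tau-\lambda_\bm)\widehat{\zeta_\bm}(\tau)$ is the sum of two terms. The first has $L^2$ norm $O(\delta(Z+\delta))$. The second comes from the endpoints $0$ and $T$ and has $L^\infty$ norm $O(\delta)$. Thus, for each fixed $\varepsilon'>0$,
\begin{equation}\label{eq:mono}
 \|\widehat{\zeta_\bm}\|_{L^2(|\tau-\lambda_\bm|>\varepsilon')}\leq C_{\varepsilon'}\,\delta(Z+1).
\end{equation}
Fix $\varepsilon>0$, and then take $\delta$ small. We combine \eqref{eq:gT} and \eqref{eq:mono} with Proposition~\ref{prop:response}(iii). Using the continuity of $\mathcal G$ at $\pm\lambda_\bm$ and the relation $\mathcal G(-\tau)=\sigma_1\overline{\mathcal G(\tau)}\sigma_1$, we get
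\begin{equation}\label{eq:wS}
 \begin{aligned}
 w&=-\sum_\bm\bigl(\zeta_\bm U_\bm+\overline{\zeta_\bm V_\bm}\bigr)+O_{L^2_t\sX^0}(\varepsilon Z+C_\varepsilon\delta),\\
 S&=\sum_\bm\bigl(\zeta_\bm h_\bm+\overline{\zeta_\bm h_\bm^*}\bigr)+O_{L^2_t\sY}(\varepsilon Z+C_\varepsilon\delta).
 \end{aligned}
\end{equation}
The numbers $\pm\lambda_\bm$ are distinct. By \eqref{eq:mono} and Plancherel's theorem, all the integrals $\int\zeta_\bm\zeta_{\bm'}\,dt$, and the integrals $\int\zeta_\bm\bar\zeta_{\bm'}\,dt$ with $\bm\neq\bm'$, are $O(\delta(Z+1)Z)$.

\proofstep{3}{The radiated mass}
The equation for $w$ gives
\[
 \frac12\|w(T)\|_2^2=\int_0^T\im\int\bar wS\,dx\,dt.
\]
Inserting \eqref{eq:wS} and using \eqref{eq:wT}, we find
\[
 \sum_\bm\mathfrak F_\bm\|\zeta_\bm\|_{L^2_t}^2\leq C(\varepsilon+\delta)Z^2+C_\varepsilon\,\delta(Z+\delta),
\]
with $C$ independent of $\varepsilon$. All the $\mathfrak F_\bm$ are positive. Choosing $\varepsilon$ and then $\delta$ small, we conclude that $Z\lesssim\delta$. With \eqref{eq:XY}, this proves the proposition.
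\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Let $\mathcal E$ be the set in Corollary~\ref{cor:generic}, and take $\mu=\omega_0\notin\mathcal E$. By scaling, it suffices to treat \eqref{eq:nls} near $\phi$. By the symmetry $u(t)\mapsto\overline{u(-t)}$, it suffices to consider $t\to+\infty$. We use the decomposition \eqref{eq:decomp}.

By \eqref{eq:residual} and Proposition~\ref{prop:bounds}, $z\in L^{2K}(0,\infty)$. Since $\dot z$ is bounded, $z(t)\to0$.

By \eqref{eq:eta}, the function $e^{i\theta}\eta$ solves
\[
 (i\partial_t+\Delta)(e^{i\theta}\eta)=e^{i\theta}\bigl(F(\eta)+A\eta+B\bar\eta+\mathcal R-i\,\mathrm{Mod}+\mathcal N\bigr).
\]
We claim that the right side and its gradient lie in $L^{4/3}_{t,x}+L^2_t\sY$. For $F(\eta)$ this is \eqref{eq:F}. For the next four terms it follows from Proposition~\ref{prop:bounds}, \eqref{eq:residual}, and \eqref{eq:mod}. The terms of $\mathcal N$ that are linear in $\eta$ are treated in the same way. The other terms and their gradients are bounded by
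\[
 (|\eta|+|\eta|^3)\,(|\eta|+|\nabla\eta|)\,W,
\]
where $W=|\Phi|+|\nabla\Phi|$ is bounded and decays exponentially, by elliptic regularity for the coefficients of $\Phi$. This expression lies in $L^{4/3}_{t,x}$. Indeed, $\eta\in L^2_t\sX^1$, and $\eta\in L^4_{t,x}\cap L^{12}_{t,x}$ by interpolation between $L^{8/3}_tL^8_x$ and $L^\infty_tH^1$.

Lemma~\ref{lem:free} now gives $u_+\in H^1$ such that
\[
 \|e^{i\theta(t)}\eta(t)-e^{it\Delta}u_+\|_{H^1}\longrightarrow0,\qquad \|u_+\|_{H^1}\lesssim\delta.
\]
In particular $\eta(t)\to0$ in $\sX^1$. Conservation of mass yields
\[
 m(\mu\omega(t))\longrightarrow M(u_0)-M(u_+).
\]
Since $m$ is strictly increasing, $\omega(t)$ converges to some $\omega_+$ with $|\omega_+-1|\lesssim\delta$. Hence $\Phi(\omega(t),z(t))\to\phi_{\omega_+}$ in $H^1$, and $\dot\theta\to\omega_+$ by \eqref{eq:mod}. This proves Theorem~\ref{thm:main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:mass}]
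By the sharp Gagliardo--Nirenberg inequality and scaling, $e(m)=0$ for $m\leq m_Q$ and $e(m)<0$ for $m>m_Q$; see \cite{CS}. The dilation $v\mapsto v(\cdot/s)$ gives $e(s^2m)\leq s^2e(m)$ for $s>1$. Thus $e(m')>e(m)$ whenever $m'<m$ and $m>m_Q$.

Fix $m>m_Q$. A radial minimizing sequence is bounded in $H^1$, and a subsequence converges in $L^4\cap L^6$. Its weak limit has energy at most $e(m)$, and therefore has mass $m$. Hence the subsequence converges in $H^1$ to a minimizer. This minimizer is a constant phase times a positive radial solution of \eqref{eq:gs}. By Proposition~\ref{prop:coercive}, its frequency $\omega_0$ is determined by $m$.

For small $\varepsilon$, all the data in the statement are therefore close to the circle $\{e^{i\theta}\varphi_{\omega_0}\}$. Theorem~\ref{thm:main} applies unless $m$ lies in the countable set $\{M(\varphi_\omega):\omega\in\mathcal E\}$.
\end{proof}

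\appendix
\section{Estimates for the free equation}
\begin{lemma}\label{lem:free}
Let $v$ solve $i\partial_tv+\Delta v=G_1+G_2$ on $[0,\infty)\times\R^2$, with $v(0)=v_0$. Then
\[
 \|v\|_{L^\infty_tL^2_x}+\|v\|_{L^{8/3}_tL^8_x}\lesssim\|v_0\|_2+\|G_1\|_{L^{4/3}_{t,x}}+\|G_2\|_{L^2_t\sY}.
\]
If the right side is finite, $e^{-it\Delta}v(t)$ converges in $L^2$ as $t\to\infty$. Moreover,
\begin{align*}
 \|v\|_{L^2_t\sX^0}&\lesssim\|v_0\|_2+\|G_1\|_{L^{4/3}_{t,x}}&&\text{if }G_2=0,\\
 \|\varrho\nabla v\|_{L^2_{t,x}}&\lesssim\|G_2\|_{L^2_t\sY}&&\text{if }v_0=G_1=0.
\end{align*}
The estimates are unchanged if a bounded real function of $t$ is added to $\Delta$.
\end{lemma}
\begin{proof}
Polar coordinates in frequency and Plancherel's theorem in time give
\[
 \sup_{x\in\R^2}\|e^{it\Delta}v_0(x)\|_{L^2_t}\lesssim\|v_0\|_2.
\]
Hence $\|e^{it\Delta}v_0\|_{L^2_t\sX^0}\lesssim\|v_0\|_2$. All assertions except the gradient bound follow from this estimate, its dual, the Strichartz estimates \cite{Cazenave}, and the Christ--Kiselev lemma \cite{CK}. The gradient bound is the inhomogeneous smoothing estimate of Kenig, Ponce, and Vega \cite{KPV}. A real function of $t$ is removed by a phase factor.
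\end{proof}

\section{Proofs of the resolvent lemmas}\label{app:proofs}
\begin{proof}[Proof of Lemma~\ref{lem:ode}]
Locally in complex $\mu$, the coefficients $A,B$ are analytic and $O(e^{-(2-\epsilon)r})$ for any fixed $\epsilon>0$. The solution $\br$ is obtained by Volterra iteration from infinity and is analytic in the parameters. The origin is a regular singular point with exponents $0,0$. This gives (i).

For (ii), choose $\gamma\in(\re\kappa,1)$ and a large $r_0$. On $[r_0,\infty)$, solve the equation for $U$ with the Dirichlet Green operator of $-\Delta+1+\tau$. Solve the equation for $V$ by Volterra integration from infinity, with leading term $j_\tau$ or $y_\tau$. This is a contraction in the norm $\sup(e^r|U|+e^{-\gamma r}|V|)$. It gives two solutions, analytic in $(\mu,\tau)$, with $U=O(e^{-r})$ and with $V-j_\tau$ or $V-y_\tau$ equal to $O(e^{-r})$.

Together with $\br$, these solutions span the space of solutions whose Wronskian $r(\bw\cdot\br'-\bw'\cdot\br)$ vanishes. Every tame solution lies in this space. For a regular solution the Wronskian equals $\bw(0)\cdot\bd$. Hence $\Psi$ is an analytic combination of the three solutions, and it spans the tame solutions when $\bd\neq0$. If $\alpha=\beta=0$, then $\Psi$ is a multiple of $\br$, so $\Psi=0$ or $\br$ is regular. In either case $\bd=0$. Formula \eqref{eq:green} is Green's identity.

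For (iii), the terms containing $A$ and $B$ are compact, and $-\Delta+1+\tau$ is invertible on the stated weighted space. The index of $-\Delta+\kappa^2$ on radial functions is read off from variation of constants. If $\gamma_2>\re\kappa$, this operator is injective and its range is the annihilator of $j_\tau$. If $|\gamma_2|<\re\kappa$, it is invertible. If $\gamma_2<-\re\kappa$, it is onto and its kernel is spanned by $j_\tau$.

For (iv), a nonzero tame solution exists, since tameness is one linear condition on the regular solutions. It satisfies
\begin{gather*}
 U=-(-\Delta+1+\tau+A)^{-1}BV,\\
 V=V(0)J_0(\ell r)+\frac\pi2\int_0^r\bigl(Y_0(\ell r)J_0(\ell s)-J_0(\ell r)Y_0(\ell s)\bigr)(AV+BU)\,s\,ds.
\end{gather*}
Use the norm $\|V\|_*:=\sup_r(\ell r)^{1/2}|V|$, which is finite by \eqref{eq:tail}. The maximum principle and the bound $(-\Delta+\ell^2)^{-1}r^{-1/2}\lesssim\ell^{-2}r^{-1/2}$ give $\|U\|_*\lesssim\ell^{-2}\|V\|_*$. Since $|J_0(s)|+|Y_0(s)|\lesssim s^{-1/2}$, the integral term has norm $O(\ell^{-1})\|V\|_*$. For large $\ell$ it follows that $V(0)\neq0$, and the stated bound holds after normalizing $V(0)=1$. No such solution decays exponentially, so $\bd\neq0$.
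\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:resolvent}]
For $\im\tau\leq0$ and $\tau\neq-1$, put $\mathcal K(\tau):=\varrho(-\Delta+1+\tau-i0)^{-1}\varrho$. By the limiting absorption principle \cite{Agmon}, this operator is compact on $L^2$, norm continuous in $\tau$, and tends to zero at infinity. Also $\im\mathcal K\geq0$, so $\re(1-i\mathcal K)\geq1$. The resolvent identity gives
\[
 \varrho R(\tau)\varrho=i\bigl(1-(1-i\mathcal K)^{-1}\bigr),\qquad
 \varrho^{-1}h=(1-i\mathcal K)^{-1}\varrho^{-1}g.
\]
This proves the lemma away from $\tau=-1$. It also shows that $R$ is bounded in the lower half-plane.

As $\tau\to-1$, the expansion of the Bessel kernel gives \cite{JN}
\[
 \mathcal K(\tau)=c(\tau)\langle\cdot,\varrho\rangle\varrho+\mathcal K_0+o(1),\qquad |c(\tau)|\to\infty,
\]
where $\mathcal K_0$ is the self-adjoint operator with kernel $-\frac1{2\pi}\varrho(x)\log|x-x'|\varrho(x')$. Let $\Pi$ be the orthogonal projection onto $\varrho^\perp$. The operator $\Pi(1-i\mathcal K_0)\Pi$ is invertible on $\varrho^\perp$. By the Schur complement formula, $(1-i\mathcal K)^{-1}$ converges in norm to its inverse, extended by zero on $\varrho$. This proves continuity at $-1$, and compactness follows.

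In the limit, $\varrho^{-1}h\perp\varrho$ and $\Pi(\varrho w-\mathcal K_0\varrho^{-1}h)=0$. These are the stated formulas at $\tau=-1$.
\end{proof}

\end{document}
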